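# Clique differences in dense families of graphs and a dimension-free quadratic Sárközy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dense subset of a vector space over $\mathbb F_p$ contains many pairs $a,\ a+P(y)$, for any polynomial map $P$ of degree at most two with $P(0)=0$. The bound is independent of $P$ and of all dimensions. This settles the Alon–Gowers problem: a family of graphs in which no symmetric difference is a clique has density $o(1)$. It also shows that symmetric rank-metric codes of fixed even minimum distance $d$ are smaller, by an unbounded factor, than optimal codes of distance $d-1$.

## 1. Introduction

Let $A_q(m,d)$ be the largest size of a *$d$-code*: a set of symmetric $m\times m$ matrices over $\mathbb F_q$ whose pairwise differences have rank at least $d$. Schmidt [14, 15] determined $A_q(m,d)$ for odd $d$. For even $d$ he solved the problem for additive codes and called the general case "somewhat mysterious". For $d=2$ and odd $q$, his linear programming bound allows a proportion $1/(q+1)+o(1)$ of all matrices; see [5] for refinements. To my knowledge, no bound tending to zero was known for any fixed $q$.

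For $q=2$ this is a known problem in Ramsey theory, since $xx^{\mathsf T}$ is the adjacency matrix of a clique with loops. The conjecture that every dense family of graphs has two members whose symmetric difference is a clique arose from Gowers's discussion [8] of the polynomial density Hales–Jewett conjecture. It is stated by Alon [1] and is Problem 1.6 of de Rancourt, Dodos and Tyros [6]. The following results were known.

* Alon [1] solved the problem for linear families. For arbitrary families, the ratio bound gives density at most $1/3+o(1)$.
* The colouring version follows from the polynomial Hales–Jewett theorem [4].
* Extremal families for several related problems are pseudorandom [6].
* Zelada [17] proved that the $d$-dimensional symmetric-difference conjecture is equivalent to the Furstenberg–Sárközy theorem for $\mathbb F_2^\omega$-valued polynomials of degree $d$. He proved it for density $\frac12-2^{-d-3}$, and showed that the usual lower bound $\delta^2-\varepsilon$ for recurrence fails when $d\ge2$.
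* The polynomial method gives Sárközy-type theorems when the domain and target have comparable dimensions [9]. Here the target has quadratically larger dimension.

**Theorem 1.** *For every prime $p$ and $\delta>0$ there is $c>0$ with the following property. Let $V,W$ be finite $\mathbb F_p$-vector spaces, let $P:V\to W$ be a polynomial map of degree at most two with $P(0)=0$, and let $\mathcal A\subseteq W$ have density at least $\delta$. Then*
$$\Pr_{a\in W,\ y\in V}\big(a\in\mathcal A,\ a+P(y)\in\mathcal A\big)\ge c .$$

In particular, there is such a pair with $y\ne0$ as soon as $|V|>1/c$.

**Corollary 2.** *Fix $\delta>0$ and let $n$ be large. Every family of at least $\delta2^{\binom n2}$ graphs on $[n]$ has two members whose symmetric difference is a clique on at least two vertices. Every family of at least $\delta2^{n^2}$ subsets of $[n]^2$ has two members with symmetric difference $\gamma\times\gamma$, for some $\gamma\neq\emptyset$.*

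*Proof.* Take $P(x)=(x_ix_j)_{i<j}$ on the even-weight vectors of $\mathbb F_2^n$, and $P(x)=xx^{\mathsf T}$ on $\mathbb F_2^n$, respectively. ∎

**Corollary 3.** *For every fixed prime power $q$ and fixed even $d$, we have $A_q(m,d)=o(A_q(m,d-1))$ as $m\to\infty$.*

*Proof.* Theorem 1 with $P(x)=xx^{\mathsf T}$ shows that $2$-codes have density $o(1)$. Write $d=2r+2$. For each $r$-dimensional subspace of $\mathbb F_q^m$, choose a symmetric matrix with that column space. These matrices form a $2$-code $\mathcal B$, because a symmetric rank-one perturbation that preserves the rank preserves the column space. Also $|\mathcal B|\ge q^{r(m-r)}$.

If $\mathcal Z$ is a $d$-code, then $\mathcal Z+\mathcal B$ is a $2$-code of size $|\mathcal Z||\mathcal B|$. So $\mathcal Z$ has density $o(q^{-rm})$. By [15], optimal $(d-1)$-codes have density $q^{-rm}$ or $q^{-r(m+1)}$. ∎

The proof gives no explicit value of $c$. It does not cover higher degrees, or Gowers's stronger conjecture in which one graph must contain the other.

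**Method.** We pack the space with smaller copies of itself so that Fourier mass moves to quadratic polynomials of lower rank. The Fourier coefficients of a given rank form a tensor. We show that it correlates with a product, a sparse tensor or a stabilizer state, or else defines an asymptotically Gaussian field. Sparse tensors in turn have linear structure or give a Poisson process. In each case we construct a packing that lowers the rank.

Increments along tilings are familiar from [13], and the alternative between restrictions and Gaussian behaviour from [11]. The restrictions in Section 5 are analogues of those in global hypercontractivity [7]. Expansions of moments over isotropic subspaces appear in [10]. Case C of Section 7 is a qualitative version, for all primes, of the inverse theorem for stabilizer states [2, 3, 12].

**Tools.** We use the method of moments for Gaussian and Poisson limits, and the following standard facts.

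* *Balog–Szemerédi–Gowers and Freiman–Ruzsa* [16]. Let $\mathcal E(S)$ count the solutions of $s_1+s_2=s_3+s_4$ in a subset $S$ of an $\mathbb F_p$-space. If $\mathcal E(S)\gg|S|^3$, then there is a subspace $H$ with $|H|\asymp|S|$, one coset of which contains $\gg|S|$ points of $S$.
* *Warning's theorem.* If $t$ polynomials of degree at most two over $\mathbb F_p$ have a common zero, their common zeros have density at least $p^{-2t}$.
* A nonzero polynomial function of degree at most $j$ is nonzero on a set of density at least $2^{-j}$.

## 2. Levels, cells and packings

Fix $p$. Put $\mathbb F=\mathbb F_p$, $V=\mathbb F^n$, $N=p^n$ and $\chi(t)=e^{2\pi it/p}$. Asymptotic notation refers to $n\to\infty$, and we pass to subsequences freely. A random linear map $\mathbb F^r\to V$ is injective with probability $1-o(1)$, and we condition on this when convenient.

Let $\mathcal Q_n$ be the space of polynomial functions $V\to\mathbb F$ of degree at most two that vanish at $0$. Let $G_n$ be its dual space, with uniform measure $\mu$, and let $\mathrm{ev}_y\in G_n$ be evaluation at $y$. The characters of $G_n$ are $\chi_Q(M)=\chi(M(Q))$ for $Q\in\mathcal Q_n$. Norms of functions on $G_n$ are $L^2(\mu)$ norms unless marked otherwise.

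For $M\in G_n$ and an affine function $u$ on $V$, define $Mu\in V$ by
$$x(Mu)=M(ux)\qquad(x\in V^*).$$
The *rank* of $M$ is the rank of the resulting map $V^*\to V$. Thus $\mathrm{ev}_y$ has rank at most one.

**Levels.** The polar form of $Q$ is $Q(y+y')-Q(y)-Q(y')$. Suppose it has rank $k$. Set $\operatorname{lev}Q=k$ if $Q$ vanishes on its radical, and $\operatorname{lev}Q=k+\frac12$ otherwise. Since $Q$ is linear on the radical, the following hold for integers $k$.

* $\operatorname{lev}Q\le k$ if and only if $Q$ factors through a linear map to $\mathbb F^k$.
* $\operatorname{lev}Q=k$ if and only if $Q=E\circ X$, where $X:V\to\mathbb F^k$ is onto and $E\in\mathcal Q_k$ has nondegenerate polar form. Given $Q$ and $E$, the map $X$ is unique up to an automorphism of $E$.
* Composition with a linear map never increases the level.

Squaring the character sum gives
$$|\mathbb E_y\chi(Q(y))|=\begin{cases}p^{-k/2}&\text{if }\operatorname{lev}Q=k\in\mathbb Z,\\0&\text{otherwise.}\end{cases}\tag{1}$$
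Write $f_k$ and $f_{\ge k}$ for the parts of the Fourier expansion of $f$ of level $k$ and of level at least $k$. A function has level at most $k$ if all its frequencies do.

**Cells.** An injective linear map $Y:\mathbb F^m\to V$ induces an injection $Y_*:G_m\to G_n$ by $(Y_*g)(Q)=g(Q\circ Y)$. It satisfies
$$Y_*\mathrm{ev}_y=\mathrm{ev}_{Yy},\qquad (Y_*g)u=Y\big(g(u\circ Y)\big).\tag{2}$$
An *$m$-cell* is a pair $C=(M,Y)$, regarded as the set $M+Y_*G_m$. Put $f|_C(g)=f(M+Y_*g)$.

A nonnegative measure $\nu$ on $m$-cells has total mass $|\nu|$ and a *load* $\ell_\nu$, defined by
$$\int\mathbb E(f|_C)\,d\nu=\mathbb E(f\ell_\nu)\quad\text{for all }f.$$
It is an *$m$-packing* if $\ell_\nu\le1$, and an *$(m,\varepsilon)$-packing* if also $|\nu|\ge1-\varepsilon$. A uniform $M$ together with any independent $Y$ has load $1$. Since levels do not increase, every packing satisfies
$$\int\|(f|_C)_{\ge k}\|^2\,d\nu\le\|f_{\ge k}\|^2.\tag{3}$$

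We use three operations on packings.

* We may *compose* them, by packing each cell with smaller cells.
* We may *subdivide* $(M,Y)$ along any subspace $\operatorname{im}Y'\subseteq\operatorname{im}Y$. This replaces it by the cells $(M',Y')$, with $M'$ uniform in the cell, and preserves the load.
* We may *discard* all cells meeting a set $Z$, at a cost in mass of at most $|G_m|\mu(Z)$.

**Lemma 4.** *If $\|\ell_\nu-1\|_1\le\eta$, there is an $(m,(|G_m|+1)\eta)$-packing $\nu'\le\nu$.*

*Proof.* Multiply the mass of $C$ by $\min_{M\in C}\min(1,1/\ell_\nu(M))$. The loss is at most $|G_m|\,\mathbb E(\ell_\nu-1)_+$. ∎

Call $w(M,Y)\ge0$ an *invariant weight* if it is bounded independently of $n$ and is unchanged when $M$ moves within the cell $(M,Y)$. Weighting the uniform measure on cells by $w$ gives load $\mathbb E_Yw(M,Y)$.

## 3. Reduction to one proposition

Let $k\ge1$ be an integer. A sequence of functions $R$ of level at most $k$ is *removable* (at level $k$) if, for all $m,\varepsilon$ and all large $n$, some $(m,\varepsilon)$-packing satisfies
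$$\int\|(R|_C)_k\|^2\,d\nu\le\varepsilon.$$

**Proposition 5.** *Let $f:G_n\to[-1,1]$ be a sequence with $\|f_k\|\gg1$. Along a subsequence there is a removable $R$ with $\|R_k\|=O(1)$ and $|\langle f_k,R\rangle|\gg1$.*

We prove this by induction on $k$ in Section 7. In the next two lemmas, assume it for $1\le k\le\kappa$, and put $\Sigma(f)=\sum_{k=1}^\kappa\|f_k\|^2$.

**Lemma 6.** *There is $a=a(p,\kappa)$ such that, for each fixed $m$, every $f:G_n\to[-1,1]$ has an $m$-packing with*
$$\int\Sigma(f|_C)\,d\nu+1-|\nu|\le ap^{-m}\|f\|^2+o(1),$$
*uniformly in $f$.*

*Proof.* Let $\operatorname{cost}(f)$ be the infimum of the left side, and put $\Pi(f)=\sum_{k=1}^\kappa\|f_{\ge k}\|^2$.

For random $Y:\mathbb F^m\to V$, the average $\mathbb E_y\chi(Q(Yy))$ differs from $\mathbb E\chi(Q)$ by $O(p^{-m})$ in mean square, because linearly independent vectors have independent uniform images. By (1) and Chebyshev's inequality, if $\operatorname{lev}Q\notin\{1,\dots,\kappa\}$ then
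$$\Pr_Y\big(\operatorname{lev}(Q\circ Y)\in\{1,\dots,\kappa\}\big)\le\theta:=a'(p,\kappa)\,p^{-m}.$$
The probability is zero if $\operatorname{lev}Q<1$. So the uniform packing gives
$$\operatorname{cost}(f)\le\Sigma(f)+\theta\Pi(f)+o(1).\tag{4}$$

Let $b=\limsup_n\sup_f(\operatorname{cost}(f)-\theta\Pi(f))$. Taking $f=0$ shows $b\ge0$, and it suffices to prove $b=0$. Take a sequence $f$ attaining $b$. If $b>0$, then (4) gives $\|f_k\|\gg1$ for some $k\le\kappa$, along a subsequence.

Take $R$ from Proposition 5. For suitable bounded scalars $t$ and a fixed $c>0$,
$$\|f_{\ge k}-tR_k\|^2\le\|f_{\ge k}\|^2-2c.$$
Apply (3) to $f_{\ge k}-tR_k$ and use the removability of $R$. Apply (3) to $f$ for the other terms of $\Pi$. For any $m',\varepsilon$ and large $n$, this gives an $(m',\varepsilon)$-packing with $\int\Pi(f|_C)\,d\nu\le\Pi(f)-c$.

If $m'$ is large, each cell has $\operatorname{cost}(f|_C)\le b+\varepsilon+\theta\Pi(f|_C)$. Composing packings gives
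$$\operatorname{cost}(f)-\theta\Pi(f)\le b+2\varepsilon-\theta c .$$
This is a contradiction for small $\varepsilon$. ∎

**Lemma 7.** *For $1\le k\le\kappa$, every real sequence $F$ of level at most $k$ with $\|F\|=O(1)$ is removable.*

*Proof.* Take $m'\ge m$ large, and then $L$ large in terms of $m'$. Apply Lemma 6 in dimension $m'$ to $L^{-1}F1_{|F|\le L}$, and discard the cells meeting $\{|F|>L\}$. The missing mass is $O(|G_{m'}|/L^2)+o(1)$, and
$$\int\|(F|_C)_k\|^2d\nu\le ap^{-m'}\|F\|^2+o(1).$$
Now subdivide into $m$-cells. By (3) the integral does not increase, since $F$ has level at most $k$. ∎

**Proof of Theorem 1, given Proposition 5.** Call a subset of $G_n$ *free* if it has no difference $\mathrm{ev}_y$ with $y\ne0$. Let $f$ be the indicator of a free set. By (2), each $h=f|_C$ is also the indicator of a free set. Fourier expansion and (1) give
$$p^{-m}\ge\mathbb E_{g,y}\,h(g)h(g+\mathrm{ev}_y)\ge(\mathbb Eh)^2-\Sigma(h)-p^{-\kappa/2}.$$
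Integrating over the packing of Lemma 6 yields
$$\mathbb Ef\le ap^{-m}+\big((a+1)p^{-m}+p^{-\kappa/2}\big)^{1/2}+o(1).$$
Choose $\kappa$, then $m$, then $n$ large. We obtain an $n=n(p,\delta)$ for which every free set has density less than $\delta/2$.

Now let $V,W,P,\mathcal A$ be as in the theorem. For each linear $Y:\mathbb F^n\to V$, applying $M$ to the coordinates of $P\circ Y$ defines a linear map $L_Y:G_n\to W$ with $L_Y\mathrm{ev}_y=P(Yy)$. Choose $Y$ and $w\in W$ uniformly. With probability at least $\delta/2$, the set $\{M:w+L_YM\in\mathcal A\}$ has density at least $\delta/2$, and so is not free.

For fixed $M$ and $y\neq0$, the pair $(w+L_YM,Yy)$ is uniform on $W\times V$. The union bound gives the theorem with $c=\delta/(2p^n|G_n|)$. ∎

## 4. Packings adapted to a subspace

Let $\mathcal W_j=(V^*)^j\oplus V^j$. For $M\in G_n$, define $\beta_M:\mathcal W_j\to V^j$ by
$$\beta_M(U,\xi)=\xi-MU,$$
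and put $L_M=\ker\beta_M$. Write $[Y]=(\operatorname{im}Y)^j$. Given a subspace $H\le\mathcal W_j$, call a cell $(M,Y)$ *$H$-null* if

* $[Y]\subseteq\beta_M(H)$, and
* every $(U,\xi)\in H$ with $\beta_M(U,\xi)\in[Y]$ satisfies $UY=0$.

A sequence of nonnegative functions $t$ on subsets of $G_n$ is *tight* if $\lim_{L\to\infty}\limsup_n\mu(t>L)=0$. It *diverges* if $\mu(t\le L)\to0$ for every $L$.

**Lemma 8.** *If $|t(M)-t(M')|=O(\operatorname{rank}(M-M'))$, then along a subsequence $t$ is tight or diverges.*

*Proof.* Suppose $\mu(t\le L)\ge\eta>0$ along a subsequence. By (1), the walk $M\mapsto M+\mathrm{ev}_y$ has nontrivial eigenvalues of modulus at most $p^{-1/2}$. So any set of density $\eta'$ can be reached from $\{t\le L\}$ in $O_{\eta,\eta'}(1)$ steps. This gives tightness. ∎

**Proposition 9.** *Suppose $|H|\asymp N^j$ and $\dim(H\cap L_M)$ is tight. Then for all $m,\varepsilon$ and large $n$ there is an $(m,\varepsilon)$-packing by $H$-null cells.*

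*Proof.* **Step 1.** First let $H$ be any subspace of dimension exactly $jn$, and put $\Omega=\Omega(H)=\{M:H\cap L_M=0\}$. We claim that some measure on $H$-null $m$-cells inside $\Omega$ has load $1_\Omega+o(1)$ in $L^1$, uniformly in $H$. It suffices to prove this along a subsequence of an arbitrary sequence of subspaces. We may assume $\mu(\Omega)\gg1$.

For $M\in\Omega$, define $B_M:V^j\to(V^*)^j$ by $B_M\beta_M(U,\xi)=U$ for $(U,\xi)\in H$. On $H$ we have $\beta_{M+g}=(1-gB_M)\beta_M$. Hence $M+g\in\Omega$ exactly when $1-gB_M$ is invertible, and then
$$B_{M+g}-B_M=B_{M+g}\,gB_M.\tag{5}$$

The $j^2$ blocks of $B_M$ are bilinear forms on $V$. Let $b_M^\ell$, for $\ell\in\mathcal L=\mathbb F^{2j^2}$, be the linear combinations of these forms and their transposes. The cell $(M,Y)$ is null exactly when $b^\ell_M(Y,Y)=0$ for all $\ell$. Here a map used as an argument stands for its image.

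By (5) and Lemma 8, we may assume that each $\operatorname{rank}b^\ell_M$ is tight or diverges. The tight indices form a subspace $\mathcal L_0$; let $d$ be its codimension. For an auxiliary map $X:\mathbb F^r\to V$, define
$$\mathcal Y(M,X)=\{Y:\ b_M^\ell(Y,Y)=0\ \ (\ell\in\mathcal L),\quad b_M^\ell(X,Y)=0\ \ (\ell\in\mathcal L_0)\}.$$
Define $\mathcal Y(M)$ in the same way with $V$ in place of $X$, and let $c(M)$ be its density among linear maps $\mathbb F^m\to V$. Put
$$\hat c(M,X)=\Pr_{Z:\mathbb F^m\to\mathbb F^r}\big(XZ\in\mathcal Y(M,X)\big).$$
This depends only on the restrictions of the forms to $\operatorname{im}X$. Let $J(M,X,Y)$ indicate that $b_M^\ell(Y,Y)=b_M^\ell(X,Y)=0$ for all $\ell\in\mathcal L$. For $\gamma>0$, set
$$w(M,Y)=1_\Omega(M)\,\mathbb E_X\frac{p^{drm}J(M,X,Y)}{\max(\hat c(M,X),\gamma)}.$$

This weight is supported on null cells, and it is invariant. Indeed, if $J=1$ and $g\in Y_*G_m$, then $gB_M$ has image in $[Y]$ and kills $[X]+[Y]$. Its square is zero, so $M+g\in\Omega$. By (5), $B_{M+g}=B_M$ on $[X]+[Y]$.

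To compute the load, expand the condition on $(X,Y)$ as
$$\mathbb E_{(\ell_{it})\in\mathcal L^{r\times m}}\ \chi\Big(\sum_{i,t}b_M^{\ell_{it}}(X_i,Y_t)\Big),$$
where $X_i,Y_t$ are the columns. For any bilinear form $b$ and any $|h|\le1$, Parseval's identity gives
$$\mathbb E_X|\mathbb E_Yh(Y)\chi(b(X,Y))|^2\le p^{-\operatorname{rank}b}.$$
So terms with some $\ell_{it}\notin\mathcal L_0$ are negligible. For fixed $r$ we obtain, in $L^1$ over $(M,X)$,
$$p^{drm}\,\mathbb E_YJ(M,X,Y)=\Pr_Y\big(Y\in\mathcal Y(M,X)\big)+o(1).$$

Outside a subset of $\Omega$ of arbitrarily small measure, the forms indexed by $\mathcal L_0$ have bounded rank. For such $M$:

* $c(M)$ is bounded below, by Warning's theorem.
* $\mathcal Y(M,X)=\mathcal Y(M)$ with probability tending to $1$ as $r\to\infty$. It suffices that $X$ span $V$ modulo the common left kernel of these forms.
* $\Pr_Z(XZ\in\mathcal Y(M))$ differs from $c(M)$ by $O(p^{2m-r})$ in mean square. This holds because $XZ$ and $XZ'$ are independent and uniform whenever $(Z,Z')$ is injective.

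Letting $n\to\infty$ and then $r\to\infty$, the load therefore approaches $1_\Omega\,c/\max(c,\gamma)$ in $L^1$. Letting $\gamma\to0$ proves the claim.

**Step 2.** Now let $H$ be as in the proposition, and fix a large integer $s$. Choose a uniform subspace $H_1\le H$ of dimension $jn-s$. Then choose a uniform $H'$ of dimension $jn$ with $H_1\le H'\le\mathcal W_j$.

For each $M$,
$$\Pr(H_1\cap L_M\ne0)=O(p^{-s}|H\cap L_M|).$$
Given $H_1\cap L_M=0$, the probability that $H'\cap L_M=0$ is a number $\gamma_0\ge\prod_{i\ge1}(1-p^{-i})>1/4$ that does not depend on $M$. By tightness, $\gamma_0^{-1}\mathbb E_{H'}1_{\Omega(H')}$ is arbitrarily close to $1$ in $L^1$ when $s$ is large. Averaging the measures of Step 1 thus gives, for any $m'$, a measure on $m'$-cells with load close to $1$. Each of its cells is $H'$-null for some $H'$.

For such a cell $(M,Y)$, put $T=\{h\in H:\beta_Mh\in[Y]\}$ and $T_1=T\cap H_1$. Then $\dim T/T_1\le s+O(1)$. Every element of $T_1$ has $UY=0$, and $\beta_M(T_1)$ has codimension at most $s$ in $[Y]$. By (2), neither $T$ nor $\beta_M|_{T_1}$ changes when $M$ moves in the cell.

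If $m'\ge m+j(2s+O(1))$, we can choose an $m$-dimensional subspace $\operatorname{im}Y'\subseteq\operatorname{im}Y$ such that $[Y']\subseteq\beta_M(T_1)$ and $UY'=0$ for all $(U,\xi)\in T$. Subdividing along it gives $H$-null cells. Apply Lemma 4. ∎

## 5. Sparse families of constraints

**Lemma 10.** *Let $u_a=v_a+e_a$ $(1\le a\le t)$ be linearly independent affine functions, with $v_a\in V^*$ and $e_a\in\mathbb F$. There are $O_t(1)$ tuples $x\in(V^*)^t$ with $\sum u_ax_a=0$ as a function. Summing over these tuples,*
$$\Pr_M(Mu_a=\xi_a\text{ for all }a)=N^{-t}\sum_x\chi\Big(\sum_ax_a(\xi_a)\Big)=O(N^{-t}).$$
*If the $v_a$ are independent, the tuples are $x_a=\sum_bc_{ab}v_b$, where $c$ ranges over*
$$\mathcal N(e)=\Big\{c:\ \sum_{a,b}c_{ab}(z_a+e_a)z_b=0\text{ for all }z\in\mathbb F^t\Big\}.$$
*Every such $c$ satisfies $c_{ab}=-c_{ba}$.*

*Proof.* The formula is orthogonality of characters. Polarising $\sum u_ax_a=0$ gives $\sum(v_a\otimes x_a+x_a\otimes v_a)=0$. If the $v_a$ are independent, evaluation on dual vectors gives the stated description. Otherwise, change basis so that $u_t=1$. Then $v_1,\dots,v_{t-1}$ are independent, there are $O(1)$ choices for $x_1,\dots,x_{t-1}$, and these determine $x_t$. ∎

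A *constraint of size $j$* is a tuple $s=(U+e,\xi)$, where $U\in(V^*)^j$ is linearly independent, $e\in\mathbb F^j$ and $\xi\in V^j$. It defines the set
$$D_s=\{M:M(U+e)=\xi\},\qquad\mu(D_s)=O(N^{-j}).$$
A cell $(M,Y)$ *respects* $s$ if it misses $D_s$ or the tuple $UY$ is linearly dependent.

**Proposition 11.** *Let $S_0$ be a set of $\asymp N^j$ constraints of size $j\ge1$. Along a subsequence there is $S\subseteq S_0$, with $|S|\gg N^j$, such that for all $m,\varepsilon$ and large $n$ some $(m,\varepsilon)$-packing consists of cells respecting every $s\in S$.*

*Proof.* We use induction on $j$. For a $j\times i$ matrix $\pi$ of rank $i$, taking linear combinations gives a constraint $s\pi$ of size $i$. A cell that respects $s\pi$ also respects $s$.

**Large fibres.** Suppose that, for some $\pi$ with $0<i<j$ and some fixed $\eta>0$, a positive proportion of $S_0$ lies in fibres of $s\mapsto s\pi$ of size at least $\eta N^{j-i}$. There are $O(N^i)$ such fibres. If there are $o(N^i)$, discard from the uniform packing the cells meeting the corresponding sets $D_{s\pi}$. Otherwise apply the induction hypothesis to these values $s\pi$ and take preimages.

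In the remaining case we may delete $o(N^j)$ constraints so that
$$\text{for }0<i<j,\text{ every fibre of every map }s\mapsto s\pi\text{ has size }o(N^{j-i}).\tag{6}$$
Constraints with $D_s=\emptyset$ are respected by every cell. So we may pass to a set $S$ of size $\asymp N^j$ in which all $D_s$ are nonempty, all constraints have the same $e$, and no two are related by an invertible $\pi$. We regard $S$ as a subset of $\mathcal W_j$.

**Large energy.** Suppose $\mathcal E(S)\gg N^{3j}$. After shrinking $S$ by a constant factor, it lies in a coset of a subspace $H$ with $|H|\asymp N^j$. Let $S^+$ consist of all points of this coset with $U$ independent. Then $\sum_{s\in S^+}\mu(D_s)=O(1)$.

If $M\in D_s$ with $s\in S^+$, then $M$ satisfies the equations of every point of $s+(H\cap L_M)$. Considering a nonzero $j\times j$ minor of $U$ shows that a proportion at least $2^{-j}$ of these points lies in $S^+$. Hence, if $\dim(H\cap L_M)$ diverges, then $\mu(\bigcup_{s\in S}D_s)=o(1)$, and we discard the cells meeting this set.

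Otherwise Lemma 8 and Proposition 9 give packings by $H$-null $(m+j)$-cells. If $D_s$ and $D_{s'}$ both meet such a cell, then $\beta_M(s-s')\in[Y]$ by (2). So $s$ and $s'$ have the same value of $UY$. Subdivide along an $m$-dimensional subspace of its kernel.

**Small energy.** Finally suppose $\mathcal E(S)=o(N^{3j})$. By Cauchy–Schwarz,
$$\text{each coset of }0\oplus V^j\text{ contains }o(N^j)\text{ points of }S.\tag{7}$$
We may assume that $|S||\mathcal N(e)|/N^j\to\theta>0$.

For an $r$-cell $(M,Y)$, say that $s$ has *label* $\lambda=(x,\alpha)$ if
$$UY=x,\qquad \xi-M(U+e)=Y\alpha.$$
Here $x\in((\mathbb F^r)^*)^j$ and $\alpha\in(\mathbb F^r)^j$. Each $s$ has at most one label, and it has one if $D_s$ meets the cell. Let $n_\lambda$ count the constraints with label $\lambda$. For a uniform cell, Lemma 10 shows that $\mathbb En_\lambda$ has a limit $\theta_\lambda$, and that $\theta_\lambda=\theta p^{-jr}$ when $x=0$ or $\alpha=0$.

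*Claim. The counts $n_\lambda$ converge jointly to independent Poisson variables.*

By the method of factorial moments, we must show that
$$\sum_{s_1,\dots,s_t\in S\text{ distinct}}\Pr(s_l\text{ has label }\lambda_l\text{ for all }l)\longrightarrow\prod_l\theta_{\lambda_l}.\tag{8}$$
We split the tuples into three classes.

*(i) All $jt$ linear parts are independent.* This holds for all but $o(N^{jt})$ tuples. Indeed, for a nonzero column $\pi$, each value of $U\pi$ is taken $o(N^j)$ times, by (6) if $j>1$ and by (7) if $j=1$.

The conditions $U_lY=x_l$ have probability $p^{-jrt}+o(1)$. Given these conditions, expand the probability over $M$ by Lemma 10. The block-diagonal matrices $c$ give the right side of (8).

Any other $c$ has a nonzero off-diagonal block. Write it as $\pi\pi'^{\mathsf T}$, where $\pi,\pi'$ are $j\times i$ matrices of rank $i\ge1$. After fixing all but two constraints, its normalised contribution is an average
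$$\mathbb E_{s,s'\in S}\ h(s)h'(s')\chi(\omega(s\pi,s'\pi')),\qquad |h|,|h'|\le1,$$
where $\omega((U,\xi),(U',\xi'))=\sum_a(U'_a(\xi_a)-U_a(\xi'_a))$ is the symplectic form on $\mathcal W_i$.

If $i<j$, the laws of $s\pi$ and $s'\pi'$ have $\ell^2$ norms $o(N^{-i/2})$ by (6). The matrix $\chi(\omega(\cdot,\cdot))$ has operator norm $N^i$, so the average is $o(1)$. If $i=j$, Hölder's inequality bounds it by
$$|S|^{-2}\,|S|^{3/4}\big(N^{2j}\mathcal E(S)\big)^{1/4}=o(1).$$

*(ii) The affine functions are independent but their linear parts are not.* There are $o(N^{jt})$ such tuples, each of probability $O(N^{-jt})$.

*(iii) The affine functions are dependent.* Fix $Y$ and drop the conditions $U_lY=x_l$. The remaining event has probability $O(N^{-d})$, where $d$ is the dimension of the span of the affine functions. It is empty unless every linear relation among them also holds among the corresponding entries of the tuples $\xi_l-Y\alpha_l$.

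Sum over $s_1,s_2,\dots$ in order. If $s_l$ increases the dimension by $j-i$, then for some $\pi$ of rank $i$ the value $s_l\pi$ is determined up to $O(1)$ choices. So there are $O(N^{j-i})$ choices for $s_l$, and this step contributes a factor $O(1)$. By (6), the factor is $o(1)$ when $0<i<j$.

It remains to treat tuples whose first deficient step has $i=j$. For these,
$$s_l=\sum_{b<l}s_bg_b+(0,Y\alpha'),\tag{9}$$
with $O(1)$ choices for the matrices $g_b$ and $\alpha'$. We show that, for independent uniform $s_b\in S$ and uniform $Y$, the right side lies in $S\setminus\{s_1,\dots,s_{l-1}\}$ with probability $o(1)$.

* Suppose $\alpha'$ has rank $h>0$. Fix the $s_b$. The right side is uniform on $N^h$ points. These lie in one fibre as in (6), or in one coset as in (7), so $o(N^h)$ of them lie in $S$.
* Suppose some $g_b$ has rank $h$ with $0<h<j$. Fix everything except $s_b$. The right side stays in one fibre, which contains $o(N^h)$ points of $S$. It takes each value with probability $o(N^{-h})$, again by (6).
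* Suppose two of the $g_b$ are invertible. The convolution of the laws of the two terms has squared $\ell^2$ norm at most $\mathcal E(S)/|S|^4=o(1/|S|)$. So it gives mass $o(1)$ to every translate of $S$.
* Otherwise the right side is $0$, or is $s_bg_b$ with $g_b$ invertible. It is then not a new element of $S$.

This proves the claim.

Take $r=m$. Let $\mathcal B_t$ be the event that $n_\lambda=t$ for all labels $(0,(e_1y,\dots,e_jy))$ with $y\in\mathbb F^m$, and $n_\lambda=0$ for all other labels. Moving $M$ by $Y_*g$ changes a label $(x,\alpha)$ to $(x,\alpha-g(x+e))$. Hence $\mathcal B_t$ is invariant. Its cells respect all of $S$.

The event $\mathcal B_t$ forces $n_0=t$, where $n_0=\#\{s\in S:M\in D_s\}$. In the Poisson limit, $\psi(t)=\Pr(\mathcal B_t\mid n_0=t)$ is positive. Define the invariant weight
$$w=\sum_{t\le t_0}1_{\mathcal B_t}/\psi(t).$$

Apply the claim with $r=2m$ and $Y=(Y_1,Y_2)$. A label with $\alpha\ne0$ contributes to the counts of at most one of the cells $(M,Y_1)$ and $(M,Y_2)$. Given $n_0$, the points with $\alpha=0$ receive independent uniform pairs $(x_1,x_2)$ in the limit. Thus the two families of counts are, in the limit, conditionally independent given $n_0$. Expanding the square gives
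$$\mathbb E_M\big(\mathbb E_Yw(M,Y)-1_{n_0\le t_0}\big)^2\to0.$$
Take $t_0$ large and apply Lemma 4. ∎

## 6. The tensor of Fourier coefficients

In this section a *space* has bounded dimension and carries a nondegenerate symmetric bilinear form $b$, which is alternating if $p=2$. A subspace is *isotropic* if $b$ vanishes on it. For a space $A$, identify $\operatorname{Hom}(V,A)$ with $A^n$ and put $\langle\xi,X\rangle=\sum_tb(\xi_t,X_t)$. Functions on $A^n$ carry the counting $\ell^2$ norm, and matrices carry the Hilbert–Schmidt norm.

Fix $f:G_n\to[-1,1]$ and $E\in\mathcal Q_k$ with nondegenerate polar form. Let $A=\mathbb F^k$ with this form. Define
$$\Psi(X)=\hat f(E\circ X)\,1_{X\text{ onto}},\qquad [\Phi]=\sum_{X\in A^n}\Phi(X)\chi_{E\circ X}\quad\text{for }\Phi\in\ell^2(A^n).$$
Then
$$\|\Psi\|=O(1),\qquad\|[\Phi]_k\|=O(\|\Phi\|),\qquad\langle f_k,[\Phi]\rangle=\langle\Psi,\Phi\rangle.\tag{10}$$
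An element $M\in G_n$ acts on $A^n$ through the symmetric matrix $(M(y_ty_{t'}))_{t,t'}$, and
$$M(E\circ(X+Z))=M(E\circ X)+M(E\circ Z)+\langle MZ,X\rangle.\tag{11}$$

**Slices.** Let $K\le A$ have radical $K_0$ of dimension $j$. Choose decompositions
$$K=K_0\oplus A_1,\qquad A=(K_0\oplus K_0')\perp A_1\perp A_2,$$
where $K_0'$ is isotropic and dual to $K_0$. Write $X=(x,U,z)$ accordingly, with $z=(z_1,z_2)$. In dual bases of $K_0$ and $K_0'$,
$$E\circ X=E\circ(0,U,z)+\tau(x),\qquad\tau(x)=\sum_{a=1}^j(U_a+e_a)x_a,\tag{12}$$
where $e$ represents the linear function $E|_{K_0}$. For $s=(U,\xi)\in(K_0')^n\times(K_0')^n$, define the matrix
$$\Psi_s(z_1,z_2)=\sum_{x\in K_0^n}\Psi(x,U,z_1,z_2)\chi(\langle\xi,x\rangle).$$
By Parseval, $\sum_s\|\Psi_s\|^2=N^j\|\Psi\|^2$.

**Lemma 12.** *We have $\|\Psi_s\|=O(1)$, uniformly in $s$ and $f$.*

*Proof.* Only those $z$ with $(U,z)$ onto contribute. By Möbius inversion, $1_{X\text{ onto}}$ is a fixed linear combination of the conditions $X\in(A')^n$, for $A'\le A$. It suffices to treat one such condition.

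For given $z$, the admissible $x$ form the empty set or a coset $x_z+(K_0\cap A')^n$. Put $Q_z=E\circ(x_z,U,z)$ and $\mathcal H=\tau((K_0\cap A')^n)$. Up to a phase, the sum over the coset is
$$|K_0\cap A'|^n\ \mathbb E\big(f\,\overline{\chi_{Q_z}}\,1_D\big),$$
where $D$ is the set of $M$ with $M(\tau(x))=\langle\xi,x\rangle$ for all $x\in(K_0\cap A')^n$. This set is empty or a coset of $\mathcal H^\perp$. By Lemma 10, $\tau$ has bounded kernel. So the sum is $O(1)$ times the Fourier coefficient $\mathbb E_{M\in D}\,f\,\overline{\chi_{Q_z}}$.

By Bessel's inequality on $D$, it remains to check that each class modulo $\mathcal H$ contains $Q_z$ for only $O(1)$ values of $z$. The class determines the polar form of $Q_z$ on $\ker U$, whose radical is $\ker U\cap\ker z$. This radical has bounded codimension, so only $O(1)$ maps $z$ vanish on it. ∎

**Contractions.** Let $B$ be a space, $\Theta\in\ell^2(B^n)$, and $T\le B$ isotropic. Define
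$$\operatorname{Red}_T\Theta(X)=\sum_{Z\in T^n}\Theta(X+Z),\qquad X\in(T^\perp/T)^n.$$
If $T\le T'$ are isotropic, then $\operatorname{Red}_{T'}=\operatorname{Red}_{T'/T}\operatorname{Red}_T$. Define also
$$\mathsf W_{Z,\xi}\Theta(X)=\Theta(X+Z)\chi(\langle\xi,X\rangle),\qquad\rho_\Theta(Z,\xi)=\langle\mathsf W_{Z,\xi}\Theta,\Theta\rangle.$$
Summing first over $\xi$ gives
$$\|\operatorname{Red}_T\Theta\|^2=N^{-\dim T}\sum_{Z,\xi\in T^n}\rho_\Theta(Z,\xi).\tag{13}$$
Write $\rho=\rho_\Psi$. For $K\le A$, put
$$I(K)=N^{-\dim K}\sum_{Z,\xi\in K^n}|\rho(Z,\xi)|^2.$$

**Lemma 13.** *Let $T\le B\perp A$ be isotropic with $T\cap B=0$. Then*
$$\|\operatorname{Red}_T(\Theta\otimes\Psi)\|=O(\|\Theta\|),$$
*and the contraction vanishes if $T\cap A\ne0$. Moreover, with the slices associated with $K$,*
$$I(K)=N^{-j}\sum_s\|\Psi_s^*\Psi_s\|^2=O(1).\tag{14}$$

*Proof.* If $T\cap A\ne0$, no element of $(T^\perp)^n$ has an onto $A$-component, so the contraction vanishes.

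Otherwise $T$ is the graph of an injection from some $K\le A$ into $B$ that reverses the sign of the form. Extend it to such an injection of $(K_0\oplus K_0')\perp A_1$. This gives coordinates $(x,U,z_1,z_3)$ on $B^n$, and the contraction becomes
$$(h,U,z_3,z_2)\longmapsto\sum_{x,z_1}\Theta(x+h,U,z_1,z_3)\,\Psi(x,U,z_1,z_2).$$
Define slices of $\Theta$ by the same formula as for $\Psi$. A Fourier transform in $h$ shows that the squared norm is
$$N^{-j}\sum_{U,\xi}\|\Theta_{U,-\xi}^{\mathsf T}\Psi_{U,\xi}\|^2\le\|\Theta\|^2\max_s\|\Psi_s\|^2.$$
Now apply Lemma 12. For (14), take $B=(A,-b)$, $\Theta=\overline\Psi$ and $T$ the diagonal copy of $K$, and use (13). ∎

**Lemma 14.** *Suppose $I(K)=o(1)$ for all $0\ne K\ne A$, and $N^{-k}\sum|\rho|^3=o(1)$. Let each of $F_1,\dots,F_r$ be a translate of $[\Psi]$ or of its conjugate. Then, uniformly in the translations,*
$$\mathbb E\prod_iF_i=\sum_{\text{pairings of }[r]}\ \prod_{\text{pairs }\{i,l\}}\mathbb E(F_iF_l)+o(1).$$

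*Proof.* Each $F_i$ comes from the tensor $\Psi_i$ of a translate of $f$ and a form $E_i=\pm E$. So Lemma 13 applies to $\Psi_i$. By (11), translation by $M$ replaces $|\rho(Z,\xi)|$ with $|\rho(Z,\xi+MZ)|$. Hence the hypotheses also hold for $\rho_i=\rho_{\Psi_i}$.

The moment is the sum of $\Theta=\bigotimes\Psi_i$ over the maps $V\to A^r$ on whose image $\bigoplus E_i$ vanishes. By Möbius inversion it equals
$$\sum_Tc_T\Lambda_T,\qquad\Lambda_T=\operatorname{Red}_T\Theta(0).$$
Here $T$ ranges over the subspaces on which $\bigoplus E_i$ vanishes. These are isotropic, the $c_T$ do not depend on $n$, and $c_T=1$ for maximal $T$.

Call $T$ *paired* if it is a direct sum of graphs of isomorphisms between the factors, along a pairing of $[r]$. Paired subspaces are maximal, and their contributions add up to the stated main term. We show by induction on $r$ that $\Lambda_T=o(1)$ for all other $T$.

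If $T=0$ and $r\geq1$, then $\Lambda_T=0$. Otherwise take a minimal set $J\subseteq[r]$ with $K=T\cap A^J\ne0$. By minimality, each projection $\pi_i:K\to A$ with $i\in J$ is injective. Adjoin the remaining factors one at a time. Lemma 13 and the transitivity of contraction give
$$|\Lambda_T|=O\Big(\Big\|\operatorname{Red}_K\bigotimes_{i\in J}\Psi_i\Big\|\Big).$$
This vanishes if $|J|=1$. In general, by (13), the square of the norm is at most
$$N^{-\dim K}\sum_{Z,\xi\in K^n}\ \prod_{i\in J}|\rho_i(\pi_iZ,\pi_i\xi)|.$$

Every $\rho_i$ is bounded. If $\dim K<k$, Cauchy–Schwarz on two factors makes this $o(1)$. If $\dim K=k$ and $|J|\ge3$, Hölder's inequality on three factors does the same.

In the remaining case $|J|=2$ and $K$ is its own orthogonal complement in $A^J$. Then $T=K\oplus T'$, with $T'$ contained in the other factors, and $\Lambda_T=\Lambda_K\Lambda_{T'}$. Since $\Lambda_K=O(1)$, induction applies. ∎

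## 7. Proof of Proposition 5

Assume the proposition for all smaller $k$. Choose $E$ so that $\|\Psi\|\gg1$ along a subsequence. By (10), it suffices to find $\Phi$ of bounded norm such that $|\langle\Psi,\Phi\rangle|\gg1$ and $[\Phi]$ is removable. In Case A we construct $R$ directly. Along a subsequence, one of four cases holds.

### Case A: $I(K)\gg1$ for a nondegenerate $K$ with $0\ne K\ne A$

By (14), the matrix $\Psi(z_1,z_2)$ has operator norm $\gg1$. Its top singular vectors are supported on onto maps. They give functions $F_1,F_2$ of bounded norm and of levels $k_1,k_2\ge1$, with $k_1+k_2=k$, such that $|\langle f_k,F_1F_2\rangle|\gg1$. Replacing $F_1$ by its real or imaginary part, we may take it to be real. Put $R=F_1F_2$, which has level at most $k$.

Suppose $Q=Q_1+Q_2$ has level $k$ and $\operatorname{lev}Q_i\le k_i$. Then $\operatorname{lev}Q_i=k_i$, and both $Q_i$ factor through the quotient by the radical of the polar form of $Q$. So $Q$ has $O(1)$ such decompositions. It follows that $\|R_k\|=O(1)$ and that, on every cell,
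$$\|(R|_C)_k\|=O\big(\|(F_1|_C)_{k_1}\|\ \|F_2|_C\|\big).$$

By Lemma 7 and induction, there is an $(m,\varepsilon)$-packing with $\int\|(F_1|_C)_{k_1}\|^2d\nu\le\varepsilon^2$. Discard the cells with $\|F_2|_C\|^2>1/\varepsilon$, which have mass $O(\varepsilon)$. Then $\int\|(R|_C)_k\|^2d\nu=O(\varepsilon)$, so $R$ is removable.

### Case B: $I(K)\gg1$ for a $K$ with radical of dimension $j\ge1$

By (14), $\sum_s\|\Psi_s\|^4\gg N^j$. Also $\sum_s\|\Psi_s\|^2=O(N^j)$ and $\|\Psi_s\|=O(1)$. Hence, for some fixed $\eta>0$, the set $S_0=\{s:\|\Psi_s\|\ge\eta\}$ has size $\asymp N^j$.

Each of its members has $U$ onto, so it defines a constraint $(U+e,\xi)$ with $e$ as in (12). Take $S\subseteq S_0$ from Proposition 11. Let $\Phi$ have slices $\Psi_s$ for $s\in S$, and zero slices otherwise. Then $\langle\Psi,\Phi\rangle=\|\Phi\|^2\asymp1$. Fourier inversion and (12) give
$$[\Phi]=\sum_{s=(U,\xi)\in S}1_{D_s}\sum_z\Psi_s(z)\chi_{E\circ(0,U,z)}.$$

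The term indexed by $s$ is supported on $D_s$, and all its frequencies have the form $E\circ(x,U,z)$. On a cell respecting $s$, this term therefore vanishes or has level less than $k$. So $[\Phi]$ is removable.

### Case C: $N^{-k}\sum|\rho|^3\gg1$

Normalise $\|\Psi\|=1$, and identify $A^n\times A^n$ with $\mathcal W_k$. The operators $\mathsf W_s$ form an orthogonal basis of all operators on $\ell^2(A^n)$. They commute up to the phases $\chi(\omega(s,s'))$, where $\omega$ is a symplectic form.

Put $\sigma=N^{-k}|\rho|^2$. Parseval's identity, applied to the projection onto $\Psi$ and its conjugate by $\mathsf W_{s'}$, gives
$$\sum_s\sigma(s)\chi(\omega(s,s'))=|\rho(s')|^2.$$
Thus $\sigma$ is a probability measure with nonnegative Fourier transform. In particular, a subspace has at least as much $\sigma$-mass as any of its cosets.

By Hölder's inequality, $\|\sigma*\sigma\|_2^2=N^{-2k}\sum|\rho|^8\gg N^{-k}$. The part of $\sigma$ where $|\rho|^2<\eta$ has squared $\ell^2$ norm at most $\eta N^{-k}$. So, for a small fixed $\eta$, Young's inequality shows that the set $\{|\rho|^2\ge\eta\}$ has energy $\gg N^{3k}$. Its size is $O(N^k)$. Hence there is a subspace $\tilde H$ with $|\tilde H|\asymp N^k$ and $\sigma(\tilde H)\gg1$.

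Write $\tilde H=H\oplus H_1$, where $H$ is the radical of $\omega$ on $\tilde H$ and $|H_1|=d^2$. The operators indexed by $H_1$ form an orthogonal basis of a copy of the $d\times d$ matrix algebra. If $\varrho$ is the density matrix of $\Psi$ on this algebra, then $\sum_{H_1}|\rho|^2=d\operatorname{tr}\varrho^2\le d$. Therefore
$$1\ll\sigma(\tilde H)\le|H|\,\sigma(H_1)\le\frac{|\tilde H|}{dN^k}.$$
So $d=O(1)$. It follows that $|H|\asymp N^k$ and $\mathbb E_{s\in H}|\rho(s)|^2\gg1$.

The operators indexed by $H$ commute. By orthogonality of characters, the last average is the sum of the fourth powers of the norms of the projections of $\Psi$ to their joint eigenspaces. So one such projection $\Phi$ has $\langle\Psi,\Phi\rangle=\|\Phi\|^2\gg1$.

The same formula shows that $|\rho|^2$ has average at least $\|\Phi\|^4$ on every subspace of $H$. By (14),
$$|H\cap(K^n\times K^n)|=O(N^{\dim K})\qquad\text{for all }K\le A.$$
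If $Z$ has image $K$, the equation $\xi=MZ$ forces $\xi\in K^n$ and has probability $O(N^{-\dim K})$. Hence $\mathbb E|H\cap L_M|=O(1)$, and Proposition 9 applies.

On an $H$-null cell $C=(M,Y)$, we have $[\Phi]|_C=\sum_x\Phi_C(x)\chi_{E\circ x}$, where
$$\Phi_C(x)=\sum_{X:\,XY=x}\Phi(X)\chi(M(E\circ X)).$$
For every $\alpha$ there is $(Z,\xi)\in H$ with $\xi-MZ=Y\alpha$ and $ZY=0$. Substitute $X+Z$ for $X$, and use (11) and the eigenvector property. This gives
$$\Phi_C(x)=\lambda_\alpha\,\chi(-\langle\alpha,x\rangle)\,\Phi_C(x),$$
with $\lambda_\alpha$ independent of $x$. So $\Phi_C$ is supported on at most one $x$. Start from $(m+k)$-cells and subdivide inside $\ker x$. Then $[\Phi]$ is constant on every cell, so it is removable.

### Case D: the hypotheses of Lemma 14 hold

Sample $X,X'$ independently from the law $|\Psi|^2/\|\Psi\|^2$. Suppose first that their row spaces meet nontrivially with probability $\gg1$. Then some nonzero $v\in V^*$ lies in the row space of $X$ with probability $\gg1$. Let $\Phi$ be the restriction of $\Psi$ to these $X$. Cells with $vY=0$ show that $[\Phi]$ is removable.

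We may therefore assume that $(X,X')$ is onto with probability $1-o(1)$. We show that $F=[\Psi]/\|[\Psi]\|$ is removable. For $Y:\mathbb F^r\to V$,
$$\mathbb E_M\,F(M+Y_*g)\overline{F(M)}=\mathbb E_X\,\chi(g(E\circ XY)).$$
For uniform $Y$, this has variance $o(1)$ and mean
$$\phi(g)=\mathbb E_{x\in A^r}\,\chi(g(E\circ x)).$$

If $E$ is equivalent to $-E$, then $F$ is real. Otherwise the product of any two translates of $F$ has mean zero. By Lemma 14, for uniform $(M,Y)$ the family $(F(M+Y_*g))_{g\in G_r}$ converges in law to a centred stationary Gaussian field $(\zeta_g)$. The field is real in the first case and circularly symmetric in the second, and $\mathbb E\,\zeta_g\overline{\zeta_{g'}}=\phi(g-g')$.

Take $r=m$. The average $a=\mathbb E_g\zeta_g$ has variance $\Pr_x(E\circ x=0)>0$. By stationarity, it is independent of $(\zeta_g-a)_g$. Consider the weight
$$w=w_1(a)\,w_2\big(\max_g|\zeta_g-a|\big),$$
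where $w_1,w_2$ are nonnegative, bounded and continuous, and are chosen as follows.

* Weighting the law of $a$ by $w_1$ gives a measure within $\eta$ of the law of $\zeta_0$ in total variation.
* The function $w_2$ is supported on $[0,\eta]$, and the second factor of $w$ has mean $1$. This is possible because a centred Gaussian vector gives positive mass to every neighbourhood of $0$.

Under the weighted law, $\zeta_0$ is $a$ plus an independent variable of modulus at most $\eta$. So its weighted law tends to its original law in total variation as $\eta\to0$. Equivalently, the bounded continuous function $\psi(z)=\mathbb E(w\mid\zeta_0=z)$ satisfies $\mathbb E|\psi(\zeta_0)-1|\to0$ as $\eta\to0$.

Evaluating $w$ on the values of $F$ on a cell defines an invariant weight $w(M,Y)$. To find its load, take $r=2m$ and $Y=(Y_1,Y_2)$. The two limiting fields share $\zeta_0$, and the formula for $\phi$ gives
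$$\mathbb E\,\zeta^{(1)}_g\overline{\zeta^{(2)}_{g'}}=\phi(g)\overline{\phi(g')}.$$
They are therefore conditionally independent given $\zeta_0$. Expanding the square gives
$$\mathbb E_M\big(\mathbb E_Yw(M,Y)-\psi(F(M))\big)^2\to0.$$

So the load is arbitrarily close to $1$ in $L^1$ when $\eta$ is small and $n$ is large. On each cell of positive weight, $F$ is within $\eta$ of a constant. By Lemma 4, $F$ is removable.

This proves Proposition 5, and hence Theorem 1. ∎
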